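\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,tikz-cd,parskip,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{alphatheorem}{Theorem}
\newtheorem{alphacorollary}[alphatheorem]{Corollary}
\renewcommand\thealphatheorem{\Alph{alphatheorem}}

\newcommand\PP{\mathbb{P}}
\newcommand\DD{\mathbb{D}}
\newcommand\Gm{\mathbb{G}_{\mathrm{m}}}
\newcommand\Db{\mathbf{D}^{\mathrm{b}}}
\newcommand\cA{\mathcal{A}}
\newcommand\cE{\mathcal{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\cI{\mathcal{I}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fM{\mathfrak{M}}
\newcommand\fS{\mathfrak{S}}
\newcommand\fW{\mathfrak{W}}
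\newcommand\fY{\mathfrak{Y}}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\HH{H}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\RHom{\mathbf{R}Hom}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\Sec{Sec}
\DeclareMathOperator\Sym{Sym}

\title{Flips of secant varieties of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Thaddeus showed that the secant varieties of a projective curve can be flipped one after the other. We construct such a sequence of standard flips, of any prescribed length, for every smooth projective surface embedded by an adjoint line bundle satisfying two inequalities of Reider type. The varieties in the sequence are smooth and projective, and the centers are projective bundles over the Hilbert schemes of points.

  We determine the nef cones of these varieties. As applications we describe the secant varieties as base loci, with a bound independent of the surface, and we obtain semiorthogonal decompositions into derived categories of Hilbert schemes.
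\end{abstract}

\section{Introduction}

\subsection*{Flips of secant varieties}
Let $\cN^+$ and $\cN^-$ be vector bundles on a smooth projective variety $B$. Suppose that a smooth variety $X^+$ contains $\PP(\cN^+)$, with normal bundle $\cN^-\otimes\cO(-1)$. Blowing it up produces the exceptional divisor $\PP(\cN^+)\times_B\PP(\cN^-)$, which can be contracted onto $\PP(\cN^-)$:
\begin{equation}
  \label{eq:flip}
  \begin{tikzcd}[column sep=small]
    & & \tilde X \arrow[dl] \arrow[dr] \\
    \PP(\cN^+) \arrow[r, hook] \arrow[drr] & X^+ \arrow[rr, dashed] & & X^- & \PP(\cN^-) \arrow[l, hook'] \arrow[dll] \\
    & & B
  \end{tikzcd}
\end{equation}
We call this a \emph{standard flip}, whatever the ranks of the two bundles. In general $X^-$ is only a smooth algebraic space.

For a smooth projective variety $S\subset\PP^N$, let $\Sec^jS$ be the union of the linear spans of its subschemes of length $j$, so that $\Sec^1S=S$. Building on work of Bertram \cite{Bertram}, Thaddeus \cite{Thaddeus} used moduli of stable pairs to prove the following.

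\begin{theorem}[Thaddeus]
  \label{thm:thaddeus}
  Let $C$ be a smooth projective curve of genus at least $2$, embedded in $\PP^N$ by $\omega_C\otimes A$, where $\deg A>2n$ and $n\geq1$. There are smooth projective varieties $X_0=\PP^N,X_1,\dots,X_n$ such that $X_j$ is obtained from $X_{j-1}$ by a standard flip over $\Sym^jC$, whose center is the strict transform of $\Sec^jC$.
\end{theorem}

The problem of extending this sequence to varieties of higher dimension was taken up by Vermeire \cite{Vermeire1,Vermeire2}. He constructed the flip of $\Sec^2S$ from the equations of $S$, and studied that of $\Sec^3S$ under further hypotheses. Longer sequences have been found for special surfaces. Arcara--Bertram \cite{AB1,AB2} identified the complexes which replace stable pairs on a surface, and obtained Mukai flops of their moduli spaces when $\omega_S$ is trivial. Martinez \cite{Martinez} constructed secant flips for the Veronese embeddings of $\PP^2$, inside the fixed locus of a duality acting on such moduli spaces. The corresponding fixed loci for K3 surfaces of Picard rank one were studied by Flapan--Macr\`i--O'Grady--Sacc\`a \cite{FMOS}.

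These constructions rely on the smoothness of the ambient moduli space of complexes, which is not available on an arbitrary surface. To our knowledge the problem has remained open for surfaces in general. Our main result solves it.

\begin{alphatheorem}
  \label{thm:A}
  Let $S$ be a smooth projective surface, let $n\geq1$, and let $A$ be an ample line bundle such that
  \begin{equation}
    \label{eq:hypothesis}
    A^2>16(n+1)\qquad\text{and}\qquad A\cdot C>4(n+1)\ \text{ for every curve } C\subset S.
  \end{equation}
  Then $L=\omega_S\otimes A$ embeds $S$ in $\PP^N=\PP(\HH^0(S,L)^\vee)$, and there is a sequence of birational maps between smooth projective varieties
  \[
    \PP^N=X_0\dashrightarrow X_1\dashrightarrow\dots\dashrightarrow X_n
  \]
  with the following properties for $1\leq j\leq n$.
  \begin{enumerate}[label=(\roman*)]
    \item The map $X_{j-1}\dashrightarrow X_j$ is a standard flip \eqref{eq:flip} over the Hilbert scheme $S^{[j]}$. The bundles $\cN^+$ and $\cN^-$ have ranks $j$ and $N+1-3j$, and their fibers at $Z\in S^{[j]}$ are
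      \[
        \HH^0(S,\wedge^2I_Z\otimes A)\qquad\text{and}\qquad\HH^0(S,\Sym^2I_Z\otimes L)^\vee.
      \]
    \item The center $\PP(\cN^+)\subset X_{j-1}$ is the strict transform of $\Sec^jS$, and $X_j$ contains $\PP^N\setminus\Sec^jS$ as an open subset.
  \end{enumerate}
  In particular, $X_1$ is the blowup of $\PP^N$ along $S$.
\end{alphatheorem}

The inequalities \eqref{eq:hypothesis} hold for the $m$th power of any ample line bundle as soon as $m\geq4n+5$.

We use the complexes and walls of Arcara--Bertram, and we follow Martinez and Flapan--Macr\`i--O'Grady--Sacc\`a in passing to self-dual objects. The additional ingredient is a dimension count on the stack of complexes with a skew-symmetric form. At a strictly semistable point the obstruction space is $\HH^2(S,\cO_S)$, which need not vanish. However, the tangent space has exactly the dimension forced by the previous member of the sequence, so smoothness passes from each chamber to the next.

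\begin{remark}
  Theorem~\ref{thm:A} describes the first $n$ birational models of the blowup, not all of them. It does not extend as stated to varieties of dimension at least $3$, whose Hilbert schemes of $j\geq4$ points are singular.
\end{remark}

\subsection*{Nef cones}
Let $H$ be the hyperplane class and $E$ the exceptional divisor on $X_1$. The varieties $X_1,\dots,X_n$ are isomorphic in codimension one, so $H$ and $E$ form a basis of each of their Picard groups.

\begin{alphatheorem}
  \label{thm:B}
  For $1\leq j\leq n$, the nef cone of $X_j$ is spanned by $jH-(j-1)E$ and $(j+1)H-jE$.
\end{alphatheorem}

We do not claim the case $j=1$ as new: nefness statements on the blowup under Reider-type hypotheses have also been obtained by Bertram, Fleck, Pan and Sullivan. For larger $j$ we get information on the equations of the higher secant varieties.

\begin{alphacorollary}
  \label{cor:C}
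  Let $1\leq j\leq n$, and let $\kappa$ be a rational number with $j<\kappa<j+1$. For sufficiently divisible $m$, the variety $\Sec^jS$ is the set-theoretic intersection of the hypersurfaces of degree $m\kappa$ which have multiplicity at least $m(\kappa-1)$ along $S$.
\end{alphacorollary}

\subsection*{Derived categories}
Because the flips are standard, the decomposition of Belmans--Fu--Raedschelders \cite{BFR} applies to each of them.

\begin{alphacorollary}
  \label{cor:D}
  Assume moreover that $N+1\geq4n$. Then $\Db(X_n)$ has a semiorthogonal decomposition consisting of $N+1-4j$ copies of $\Db(S^{[j]})$ for each $j=0,\dots,n$.
\end{alphacorollary}

For K3 surfaces of Picard rank one, decompositions of this kind were used by Aravena \cite{Aravena}.

\paragraph{Conventions}
We work over $\mathbb{C}$, and $\PP(V)$ parametrizes lines in $V$. We fix $S$, $n$ and $A$ satisfying \eqref{eq:hypothesis}, and write $q=\dim\HH^1(S,\cO_S)$. The length of a finite scheme $Z$ is denoted $|Z|$, and $I_Z^\vee$ is the derived dual of its ideal sheaf.

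\section{A stability criterion for extensions}
\label{section:stability}
The estimates in this section are in the spirit of the proof of Reider's theorem in \cite{AB1}.

For $F\in\Db(S)$ we write
\[
  \ch(F)\cdot\mathrm{e}^{-A/2}=(r(F),c(F),e(F)),\qquad d(F)=A\cdot c(F),
\]
and we use the slope $\mu=d/r$ for torsion-free sheaves. Let $\mathcal{T}$ consist of the sheaves all of whose nonzero torsion-free quotients have $\mu>0$. Let $\mathcal{F}$ consist of the torsion-free sheaves all of whose nonzero subsheaves have $\mu\leq0$. The tilted heart $\cA=\langle\mathcal{F}[1],\mathcal{T}\rangle$ is an abelian category on which $d\geq0$. Subobjects and quotients are taken in $\cA$ unless we speak of sheaves.

For a real number $\kappa<A^2/8$ we set
\[
  \theta_\kappa(F)=\Bigl(\frac{A^2}{8}-\kappa\Bigr)r(F)-e(F).
\]
Then $\theta_\kappa+\sqrt{-1}\,d$ is the central charge of a Bridgeland stability condition with heart $\cA$, see \cite{AB2} and \cite[\S6]{MS}. An object $\cE\in\cA$ with $\theta_\kappa(\cE)=0$ is \emph{$\kappa$-semistable} (resp.~\emph{$\kappa$-stable}) precisely when $\theta_\kappa(F)\geq0$ (resp.~$>0$) for all proper nonzero subobjects $F$. From now on $0\leq\kappa\leq n+1$.

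Let $\DD=\mathbf{R}\mathcal{H}om(-,A)[1]$ and $B_j=S^{[j]}\times\Pic^0(S)$. For $b=(Z,\xi)\in B_j$ we define
\[
  \cI_b=I_Z\otimes A\otimes\xi,\qquad\cJ_b=\DD\cI_b=I_Z^\vee\otimes\xi^{-1}[1].
\]
Here $\cH^{-1}(\cJ_b)=\xi^{-1}$, and $\cH^0(\cJ_b)$ has finite length. Both objects lie in $\cA$ and have $d=A^2/2$, while
\[
  \theta_\kappa(\cI_b)=j-\kappa,\qquad\theta_\kappa(\cJ_b)=\kappa-j.
\]

\begin{lemma}
  \label{lemma:numerical}
  Let $G$ be a torsion-free sheaf. Then $\theta_\kappa(G)>0$ in each of the following cases:
  \begin{enumerate}[label=(\roman*)]
    \item $r(G)\geq2$, $|d(G)|\leq A^2/2$, and the Harder--Narasimhan slopes of $G$ all lie in $[0,A^2/2]$ or all lie in $[-A^2/2,0]$;
    \item $r(G)=1$ and $c(G)\equiv\pm(A/2-C)$, where $C\neq0$ is effective and $A\cdot C\leq A^2/2$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  By the Bogomolov inequality and the Hodge index theorem, a slope semistable sheaf satisfies $e\leq d\mu/(2A^2)$. In case (i), summing over the Harder--Narasimhan factors gives $e(G)\leq|d(G)|/4\leq A^2/8$. Hence $\theta_\kappa(G)\geq A^2/8-2\kappa>0$.

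  In case (ii) we have $e(G)\leq c(G)^2/2$ and $C^2\leq(A\cdot C)^2/A^2\leq A\cdot C/2$. Hence
  \[
    \theta_\kappa(G)\geq\frac{A\cdot C-C^2}{2}-\kappa\geq\frac{A\cdot C}{4}-\kappa>0.\qedhere
  \]
\end{proof}

\begin{lemma}
  \label{lemma:subobjects}
  Let $b=(Z,\xi)\in B_j$.
  \begin{enumerate}[label=(\roman*)]
    \item A nonzero subobject $F\subset\cI_b$ either satisfies $\theta_\kappa(F)>0$, or equals $\cI_{(W,\xi)}$ for a finite subscheme $W\supset Z$.
    \item A nonzero proper quotient $Q$ of $\cJ_b$ satisfies $\theta_\kappa(Q)<0$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (i) The object $F$ is a sheaf in $\mathcal{T}$, and the kernel of the map of sheaves $F\to\cI_b$ lies in $\mathcal{F}$. So $F$ is torsion-free, with slopes in $(0,A^2/2]$, and $d(F)\leq d(\cI_b)=A^2/2$. If $r(F)\geq2$ we apply lemma~\ref{lemma:numerical}(i). If $r(F)=1$, then $F$ is a subsheaf $I_W\otimes A(-C)\otimes\xi$ with $C$ effective, and $d(F)>0$ gives $A\cdot C<A^2/2$. Either $C=0$, or lemma~\ref{lemma:numerical}(ii) applies.

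  (ii) Let $F\neq0$ be the kernel of $\cJ_b\to Q$, and let $G=\cH^{-1}(Q)\in\mathcal{F}$. There is an exact sequence of sheaves
  \[
    0\to\cH^{-1}(F)\to\xi^{-1}\to G\to\cH^0(F)\to\cH^0(\cJ_b)\to\cH^0(Q)\to0.
  \]
  Thus $\cH^0(Q)$ has finite length $\ell$, and $\theta_\kappa(Q)=-\theta_\kappa(G)-\ell$. If $G=0$ then $\ell>0$ and we are done.

  Assume $G\neq0$. The cokernel of $\xi^{-1}\to G$ has finite colength in $\cH^0(F)$, so it lies in $\mathcal{T}$. Therefore $\xi^{-1}\to G$ is nonzero, hence injective, and the slopes of $G$ lie in $[-A^2/2,0]$. Moreover $|d(G)|=d(Q)\leq A^2/2$. If $r(G)=1$, then $G=I_W\otimes\xi^{-1}(C)$ with $C$ effective and $A\cdot C\leq A^2/2$. By lemma~\ref{lemma:numerical} we get $\theta_\kappa(G)>0$, unless $G=\xi^{-1}$.

  In this last case $F$ is a sheaf of finite length. That is impossible, because $\Hom(\cO_x,\cJ_b)=\Hom(I_Z,\cO_x[-1])=0$ for all $x\in S$.
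\end{proof}

\begin{corollary}
  \label{cor:stable}
  Let $0\leq j\leq n+1$ and $\xi\in\Pic^0(S)$.
  \begin{enumerate}[label=(\roman*)]
    \item For $b\in B_j$, the objects $\cI_b$ and $\cJ_b$ are $j$-stable.
    \item For $Z,W\in S^{[j]}$, the derived tensor product $I_Z\otimes I_W$ is a sheaf, and $I_Z\otimes I_W\otimes L\otimes\xi^2$ has no higher cohomology.
    \item If $|Z|,|W|\leq n+1$, then $Z\cup W$ imposes independent conditions on the sections of $L\otimes\xi^2$. In particular this line bundle is very ample.
  \end{enumerate}
\end{corollary}

\begin{proof}
  Part (i) is lemma~\ref{lemma:subobjects} with $\kappa=j$.

  For (ii), we have $\mathcal{T}or_i(I_Z,I_W)=\mathcal{T}or_{i+2}(\cO_Z,\cO_W)=0$ for $i\geq1$. By Serre duality,
  \[
    \HH^i(S,I_Z\otimes I_W\otimes L\otimes\xi^2)^\vee\cong\Ext^{1-i}(\cI_{(Z,\xi)},\cJ_{(W,\xi)}).
  \]
  This vanishes for $i\geq1$, as the two objects are stable of the same phase and not isomorphic.

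  For (iii), choose $Z'\supset Z$ and $W'\supset W$ of length $n+1$. The map $I_{Z'}\otimes I_{W'}\to I_{Z\cup W}$ has kernel and cokernel of finite length, so (ii) gives $\HH^1(S,I_{Z\cup W}\otimes L\otimes\xi^2)=0$.
\end{proof}

We say that $\cE\in\cA$ \emph{has level $j$} if there is an exact sequence
\begin{equation}
  \label{eq:extension}
  0\to\cJ_{(Z,\xi)}\to\cE\to\cI_{(Z,\xi)}\to0
\end{equation}
with $|Z|\leq j$, such that no inclusion $\cI_{(W,\xi)}\subset\cI_{(Z,\xi)}$ with $|W|\leq j$ lifts to $\cE$. An object can have several levels. It determines $\xi$, since $\cH^{-1}(\cE)=\xi^{-1}$.

\begin{proposition}
  \label{prop:criterion}
  Let $\cE$ have level $j\leq n$. Then $\cE$ is $\kappa$-stable for $j<\kappa<j+1$, and it is $(j+1)$-semistable. Moreover, either $\cE$ is $(j+1)$-stable and has level $j+1$, or it contains $\cI_{(W,\xi)}$ for some $W\in S^{[j+1]}$.
\end{proposition}

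\begin{proof}
  Let $i=|Z|$ and $i<\kappa\leq n+1$. Let $F\subset\cE$ be a proper nonzero subobject, let $F'$ be its intersection with $\cJ_{(Z,\xi)}$, and let $F''$ be its image in $\cI_{(Z,\xi)}$.

  By lemma~\ref{lemma:subobjects}(i) we have $\theta_\kappa(F'')\geq i-\kappa$, with equality only for $F''=\cI_{(Z,\xi)}$. If $F'\neq0$, then lemma~\ref{lemma:subobjects}(ii) gives $\theta_\kappa(F')\geq\kappa-i$, with equality only for $F'=\cJ_{(Z,\xi)}$. Since $F\neq\cE$, we get $\theta_\kappa(F)>0$ in this case.

  If $F'=0$, then either $\theta_\kappa(F)>0$, or $F$ is a lift of some $\cI_{(W,\xi)}$. Such a lift has $\theta_\kappa(F)=|W|-\kappa$, and $|W|\geq j+1$ by assumption. All the assertions follow.
\end{proof}

The link with secant varieties comes from the case $Z=\emptyset$. A nonzero element
\[
  \varphi\in\Ext^1(A\otimes\xi,\xi^{-1}[1])=\HH^0(S,L\otimes\xi^2)^\vee
\]
defines an extension \eqref{eq:extension}, which we denote $\cE_\varphi$. The subobject $\cI_{(W,\xi)}$ lifts to $\cE_\varphi$ exactly when $\varphi$ vanishes on $\HH^0(S,I_W\otimes L\otimes\xi^2)$, that is, when $[\varphi]$ lies in the span $\langle W\rangle$. Taking spans and secant varieties with respect to $L\otimes\xi^2$, we find that
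\begin{equation}
  \label{eq:secant}
  \cE_\varphi\text{ has level }j\iff[\varphi]\notin\Sec^jS.
\end{equation}

\begin{lemma}
  \label{lemma:span}
  Let $1\leq j\leq n+1$ and let $Z\in S^{[j]}$ be reduced. For general $[\varphi]\in\langle Z\rangle$, the object $\cE_\varphi$ has level $j-1$ and contains $\cI_{(Z,\xi)}$.
\end{lemma}

\begin{proof}
  If $|W|<j$, then $\langle Z\rangle\cap\langle W\rangle=\langle Z\cap W\rangle$ by corollary~\ref{cor:stable}(iii). It therefore suffices to take $[\varphi]$ outside the spans of the finitely many proper subschemes of $Z$.
\end{proof}

\section{Moduli of skew-symmetric complexes}
\label{section:moduli}
Let $v$ be the numerical class of $A\oplus\cO_S[1]$, which is also that of every extension \eqref{eq:extension}. Fix an integer $0\leq j\leq n+1$. We use two known results.
\begin{itemize}
  \item The $j$-semistable objects of class $v$ in $\cA$ form an open substack $\fM^j$ of the stack of complexes, of finite type and with affine diagonal. It has a proper good moduli space, whose points are the S-equivalence classes. See \cite{Toda}, \cite[\S6]{MS} and \cite[\S7]{AHLH}.
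  \item The functor $\DD$ preserves the $j$-semistable objects of class $v$. This is the duality theorem of \cite{Martinez}, composed with a twist by a line bundle.
\end{itemize}

Let $\fS^j$ be the stack of pairs $(\cE,\beta)$, where $\cE\in\fM^j$ and $\beta\colon\wedge^2\cE\to A[1]$ induces an isomorphism $\cE\cong\DD\cE$. Here $\wedge^2$ and $\Sym^2$ are the two summands of the derived tensor square. Since $\DD\cE\in\cA$, there are no negative Ext groups from $\cE$ to $\DD\cE$. So skew-symmetry is a closed condition on $\beta$, and $\fS^j$ is affine and of finite type over $\fM^j$. By \cite[lemma~4.14]{Alper} it has a good moduli space
\[
  \pi\colon\fS^j\to G^j,
\]
which is affine over that of $\fM^j$, and hence separated.

A simple object carries at most one form $\beta$ up to isomorphism, and the resulting pair has automorphism group $\mu_2$. For $b\in B_j$, the object $\cI_b\oplus\cJ_b$ carries the hyperbolic form. As there are no maps between the two summands, this is its only form up to isomorphism. We obtain a closed point $p_b\in\fS^j$ with stabilizer $\Gm$, which acts with weight $1$ on $\cI_b$ and weight $-1$ on $\cJ_b$.

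\begin{lemma}
  \label{lemma:degenerate}
  If $(\cE,\beta)\in\fS^j$ and $\cE$ contains $\cI_b$ for some $b\in B_j$, then $\cE/\cI_b\cong\cJ_b$, and $(\cE,\beta)$ specializes to $p_b$.
\end{lemma}

\begin{proof}
  Dualizing the inclusion gives a nonzero map $\cE\cong\DD\cE\to\cJ_b$. It is surjective because $\cJ_b$ is stable, and it vanishes on $\cI_b$. Its kernel is $\cI_b$ because the classes of $\cI_b$ and $\cJ_b$ add up to $v$.

  Thus $\beta$ identifies the filtration $\cI_b\subset\cE$ with the dual filtration. It therefore extends over the Rees family of this filtration, and the central fiber is $p_b$.
\end{proof}

The form $\beta$ identifies $\RHom(\cE,\cE)$ with $\RHom(\cE\otimes\cE,A[1])$. Under this identification the infinitesimal action on $\beta$ is, up to a scalar, the projection to $\RHom(\wedge^2\cE,A[1])$. Hence the deformations of $(\cE,\beta)$ are governed by the other summand
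\[
  \fg=\RHom(\Sym^2\cE,A[1]):
\]
the tangent space is $\HH^1(\fg)$, and the obstructions lie in $\HH^2(\fg)$.

\begin{proposition}
  \label{prop:tangent}
  Let $b=(Z,\xi)\in B_j$. At the point $p_b$ we have $\HH^1(\fg)=N^+\oplus T^0\oplus N^-$, where
  \begin{align*}
    N^+&=\HH^0(S,\wedge^2I_Z\otimes A\otimes\xi^2)\subset\Ext^1(\cJ_b,\cI_b), & \dim N^+&=j,\\
    T^0&=\Ext^1(\cI_b,\cI_b), & \dim T^0&=2j+q,\\
    N^-&=\HH^0(S,\Sym^2I_Z\otimes L\otimes\xi^2)^\vee\subset\Ext^1(\cI_b,\cJ_b), & \dim N^-&=N+1-3j.
  \end{align*}
  These summands have weights $2$, $0$ and $-2$, and their total dimension is $N+1+q$. The obstruction space is $\HH^2(\fg)=\Ext^2(\cI_b,\cI_b)$, which has weight $0$.
\end{proposition}

\begin{proof}
  We decompose $\Sym^2(\cI_b\oplus\cJ_b)$. Using $\Sym^2(F[1])=(\wedge^2F)[2]$ and Serre duality, we find
  \begin{align*}
    \RHom(\Sym^2\cJ_b,A[1])&=\mathbf{R}\Gamma(S,\wedge^2I_Z\otimes A\otimes\xi^2)[-1],\\
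    \RHom(\cI_b\otimes\cJ_b,A[1])&=\RHom(\cI_b,\cI_b),\\
    \RHom(\Sym^2\cI_b,A[1])&=\mathbf{R}\Gamma(S,\Sym^2I_Z\otimes L\otimes\xi^2)^\vee[-1].
  \end{align*}
  By corollary~\ref{cor:stable}(ii), both $\wedge^2I_Z$ and $\Sym^2I_Z$ are sheaves, and the third complex is concentrated in degree $1$. So is the first, because $\wedge^2I_Z$ is supported on $Z$.

  The tensor square of $I_Z$ has Chern character $1-2j[\mathrm{pt}]$, and the second Adams operation gives $1-4j[\mathrm{pt}]$. Therefore
  \[
    \ch(\wedge^2I_Z)=j[\mathrm{pt}],\qquad\ch(\Sym^2I_Z)=1-3j[\mathrm{pt}].
  \]
  As $\chi(L\otimes\xi^2)=N+1$, this gives the dimensions of $N^+$ and $N^-$. Finally, $T^0$ is the tangent space to the moduli space of rank one torsion-free sheaves, which near $\cI_b$ is the smooth variety $B_j$.
\end{proof}

Taking $j=n+1$ shows that $N+1\geq3(n+1)$. In particular $\dim N^-\geq3$ for $j\leq n$.

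\begin{remark}
  It is important to use $\Sym^2I_Z$ and not $I_Z^2$. The colength of $I_Z^2$ can exceed $3j$: for $I_Z=\mathfrak{m}_x^2$ it is $10$. The torsion of $\Sym^2I_Z$ makes up the difference, which is why $\dim N^-$ is constant on the whole Hilbert scheme.
\end{remark}

\section{Construction of the flips}
\label{section:flips}
In this section we prove theorem~\ref{thm:A} with smooth proper algebraic spaces in place of projective varieties. Projectivity is proved in section~\ref{section:nef}. We first let $\xi$ vary, and pass to the fiber over $\xi=\cO_S$ at the end.

\begin{proposition}
  \label{prop:induction}
  For $0\leq j\leq n$ there is an open substack $\fY_j\subset\fS^j$ such that
  \begin{enumerate}[label=(\alph*)]
    \item $\fY_j$ is a $\mu_2$-gerbe over a smooth, proper, irreducible algebraic space $Y_j$ of dimension $N+q$;
    \item every object parametrized by $\fY_j$ has level $j$;
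    \item every $\cE_\varphi$ of level $j$ occurs in $\fY_j$.
  \end{enumerate}
  For $j\geq1$, the spaces $Y_{j-1}$ and $Y_j$ are related by a standard flip over $B_j$, for bundles with fibers $N^+$ and $N^-$. Its center in $Y_{j-1}$ consists of the objects which are not $j$-stable.
\end{proposition}

The proof is by induction on $j$, in three steps:
\begin{enumerate}
  \item $\fS^j$ is smooth at the points $p_b$ (lemma~\ref{lemma:smooth});
  \item these points lie on a smooth connected component with proper good moduli space (lemma~\ref{lemma:component});
  \item $\fY_{j-1}$ and $\fY_j$ are the two sides of a variation of GIT on this component.
\end{enumerate}
When $j\geq1$ we assume that $\fY_{j-1}$ has been constructed. Its objects are $j$-semistable by proposition~\ref{prop:criterion}. Since semistability is an open condition, $\fY_{j-1}$ is then also an open substack of $\fS^j$.

\subsection{Smoothness}
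By the \'etale slice theorem \cite[theorem~4.12]{AHR}, there is an affine $\Gm$-scheme $U$ with a fixed point $u$ and a cartesian diagram
\begin{equation}
  \label{eq:slice}
  \begin{tikzcd}
    {[U/\Gm]} \arrow[r] \arrow[d] & \fS^j \arrow[d, "\pi"] \\
    U/\!\!/\Gm \arrow[r] & G^j
  \end{tikzcd}
\end{equation}
with \'etale horizontal maps, sending $u$ to $p_b$. The tangent space of $U$ at $u$ is $\HH^1(\fg)$.

\begin{lemma}
  \label{lemma:smooth}
  For every $b\in B_j$, the stack $\fS^j$ is smooth of dimension $N+q$ at $p_b$. If $j\geq1$, then $p_b$ lies in the closure of $\fY_{j-1}$.
\end{lemma}

\begin{proof}
  Let $j=0$. The completion of $U$ at $u$ is the zero locus of a formal $\Gm$-equivariant map $\HH^1(\fg)\to\HH^2(\fg)$. The target has weight $0$, and the source has no positive weights because $N^+=0$. So the map factors through $T^0$. It vanishes on $T^0$, which is the tangent space to the smooth family $\{p_b\}_{b\in B_0}$. Hence it is zero.

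  Let $j\geq1$, and first let $b=(Z,\xi)$ with $Z$ reduced. By lemma~\ref{lemma:span} and property (c), some object of $\fY_{j-1}$ contains $\cI_b$. By lemma~\ref{lemma:degenerate} it specializes to $p_b$. The reduced subschemes are dense in $S^{[j]}$, so every $p_b$ lies in the closure of $\fY_{j-1}$.

  It follows that $\fS^j$ has dimension at least $N+q$ at $p_b$, so that $\dim_uU\geq N+q+1$. By proposition~\ref{prop:tangent} this is the dimension of the tangent space. Hence $U$ is smooth at $u$.
\end{proof}

Write $\fS^j_B$ for the set of points of $\fS^j$ which specialize to $p_b$ for some $b\in B_j$. It is the preimage under $\pi$ of the image of $B_j$.

\begin{lemma}
  \label{lemma:component}
  Let $\fW=\fY_{j-1}\cup\fS^j_B$, where $\fY_{-1}=\emptyset$. Then $\fW$ is a smooth connected component of $\fS^j$, and its good moduli space $\overline{Y}$ is proper.
\end{lemma}

\begin{proof}
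  By induction and lemma~\ref{lemma:smooth}, the stack $\fS^j$ is smooth at every point of $\fW$.

  Let $j=0$. The image of $B_0$ in $G^0$ is proper, hence closed. It is also open: there are no positive weights, so near $u$ the quotient $U/\!\!/\Gm$ coincides with the fixed locus, which parametrizes the points $p_b$. This proves the lemma for $j=0$.

  Let $j\geq1$, and let $\overline{Y}$ be the image of $Y_{j-1}$ in $G^j$. It is proper and closed. By lemma~\ref{lemma:smooth} it contains all the $\pi(p_b)$.

  By proposition~\ref{prop:criterion} and lemma~\ref{lemma:degenerate}, a point of $\fY_{j-1}$ either lies in $\fS^j_B$ or is $j$-stable. In the second case it is the only point in its fiber under $\pi$. Therefore $\pi^{-1}(\overline{Y})=\fW$, and $\fW$ is closed.

  The only irreducible component of $\fS^j$ through $p_b$ is the closure of $\fY_{j-1}$. So this closure contains $\fS^j_B$, and equals $\fW$. An irreducible component along which $\fS^j$ is smooth is a connected component.
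\end{proof}

\subsection{Crossing the wall}

\begin{proof}[Proof of proposition~\ref{prop:induction}]
  Put $T=N^+\oplus T^0\oplus N^-$. As $U$ is smooth at $u$, Luna's lemma allows us to shrink \eqref{eq:slice} so that $U\to U/\!\!/\Gm$ is an \'etale base change of $T\to T/\!\!/\Gm$. We read off the geometry of $\fW\to\overline{Y}$ from this model. Away from $\fS^j_B$ there is nothing to describe, since there $\fW$ is a $\mu_2$-gerbe over $\overline{Y}$.

  A fixed point near $u$ splits as the sum of a deformation of $\cI_b$ and its dual. So $T^0$ corresponds to the closed substack $B_j\times\mathrm{B}\Gm\subset\fW$ of split objects. Its normal bundle decomposes by weight as $\cN^+\oplus\cN^-$, with fibers $N^+$ and $N^-$.

  The points whose orbit closure meets $T^0$ form the subspaces $N^+\oplus T^0$ and $T^0\oplus N^-$. Such a point gives an equivariant family over $\mathbb{A}^1$ with split central fiber, that is, an extension. The sign of the weight shows that on the first subspace the subobject is of the form $\cI_{b'}$, and on the second it is of the form $\cJ_{b'}$. Outside $T^0$ the stabilizer is finite, so the extension does not split.

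  Let $\fW^+\subset\fW$ consist of the objects containing no $\cJ_{b'}$ with $b'\in B_j$, and let $\fW^-$ consist of those containing no $\cI_{b'}$. In the model, $\fW^\pm$ is the locus where the $N^\pm$-coordinate is nonzero. Thus $\fW^\pm$ is open, and it is a $\mu_2$-gerbe over a smooth algebraic space $Y^\pm$, modeled on
  \[
    T^0\times\mathrm{Tot}\bigl(N^\mp\otimes\cO_{\PP(N^\pm)}(-1)\bigr)\longrightarrow T/\!\!/\Gm.
  \]
  In particular $Y^\pm$ is proper over $\overline{Y}$, and therefore proper. We set $\fY_j=\fW^-$ and $Y_j=Y^-$, which gives (a).

  An object of $\fW^-$ is either a $j$-stable object of $\fY_{j-1}$, or a non-split extension \eqref{eq:extension} with $|Z|=j$. It has level $j$ by proposition~\ref{prop:criterion} in the first case, and by definition in the second. This gives (b).

  For $j=0$, the space $Y_0$ is a $\PP^N$-bundle over $\Pic^0(S)$. The extension class defines an injective morphism from its fiber over $\xi$ to $\PP(\HH^0(S,L\otimes\xi^2)^\vee)$. Both are projective spaces of dimension $N$, so this is an isomorphism, and (c) holds. For $j\geq1$, an object $\cE_\varphi$ of level $j$ also has level $j-1$. It lies in $\fY_{j-1}$ and is $j$-stable, so it lies in $\fW^-$. This gives (c).

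  Finally, let $j\geq1$. The objects of $\fY_{j-1}$ are $\kappa$-stable for $j-1<\kappa<j$, whereas $\theta_\kappa(\cJ_{b'})<0$ for $b'\in B_j$. Hence $\fY_{j-1}\subset\fW^+$. So $Y_{j-1}$ is open in the separated irreducible space $Y^+$. Being proper over $\mathbb{C}$, it equals $Y^+$.

  Blow up $\fW$ along $B_j\times\mathrm{B}\Gm$, remove the strict transform of $\fS^j_B$, and take the coarse space $\tilde Y$. Its exceptional divisor is $\PP(\cN^+)\times_{B_j}\PP(\cN^-)$. In the model,
  \[
    \tilde Y=T^0\times\mathrm{Tot}\bigl(\cO_{\PP(N^+)\times\PP(N^-)}(-1,-1)\bigr),
  \]
  and this is the blowup of both $Y^+$ and $Y^-$ along their zero sections. This statement can be checked \'etale locally on $\overline{Y}$, so we obtain the diagram \eqref{eq:flip}.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:A}, except for projectivity]
  The line bundle $L$ is very ample by corollary~\ref{cor:stable}(iii).

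  We claim that $\cE\mapsto\xi$ is a smooth morphism $Y_j\to\Pic^0(S)$. This is clear for $j=0$. Assume it for $j-1$. By proposition~\ref{prop:criterion}, the restriction to the center of the flip is the projection $\PP(\cN^+)\to B_j\to\Pic^0(S)$. So the induced morphism on $\tilde Y$ descends to $Y_j$. There it is smooth away from $\PP(\cN^-)$ by induction, and it is smooth along $\PP(\cN^-)$ because its restriction to $\PP(\cN^-)$ is.

  Let $X_j$ be the fiber of $Y_j$ over $\cO_S$, so that $X_0=\PP^N$. The centers are smooth over $\Pic^0(S)$, so each flip restricts to a standard flip $X_{j-1}\dashrightarrow X_j$ over $S^{[j]}$. With proposition~\ref{prop:tangent}, this proves (i).

  By induction $X_{j-1}$ contains $\PP^N\setminus\Sec^{j-1}S$. By \eqref{eq:secant} the center meets this open set in $\Sec^jS\setminus\Sec^{j-1}S$, which is non-empty by lemma~\ref{lemma:span}. The center is irreducible, so (ii) follows.
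\end{proof}

\section{Projectivity and nef cones}
\label{section:nef}
We need the following two results. The first is the positivity theorem of \cite[lemma~3.3 and theorem~4.1]{BM}, stated for our stability conditions. The second is the main result of \cite{VP}.

\begin{proposition}[Bayer--Macr\`i]
  \label{prop:BM}
  Let $X$ be a proper algebraic space, and let $\cE$ be a family of $\kappa$-semistable objects of class $v$ parametrized by $X$. The formula
  \[
    \ell_\kappa\cdot C=\theta_\kappa\bigl(\mathbf{R}\mathrm{pr}_{S,*}(\cE|_{S\times C})\bigr)
  \]
  defines a nef divisor class $\ell_\kappa$ on $X$. For an integral curve $C$, we have $\ell_\kappa\cdot C=0$ if and only if two general points of $C$ parametrize S-equivalent objects.
\end{proposition}

\begin{proposition}[Villalobos-Paz]
  \label{prop:VP}
  A smooth proper algebraic space $X$ over $\mathbb{C}$ which is not projective contains a rational curve $C$ such that $-[C]$ lies in the closed cone of curves of $X$.
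\end{proposition}

\begin{proof}[Proof of projectivity and of theorem~\ref{thm:B}]
  The obstruction to the existence of a universal complex on $S\times X_j$ is a Brauer class on the smooth space $X_j$. It vanishes at the generic point, because the $\cE_\varphi$ form a family over $\PP^N$, so it is zero. We thus obtain classes $\ell_\kappa$ on $X_j$, which depend affine-linearly on $\kappa$. They do not depend on the choice of universal complex, since $\theta_\kappa(v)=0$.

  By propositions~\ref{prop:induction} and~\ref{prop:criterion}, the objects of $X_j$ are $\kappa$-semistable for $j\leq\kappa\leq j+1$. So $\ell_\kappa$ is nef in this range. For $j<\kappa<j+1$ the objects are stable and pairwise non-isomorphic, so $\ell_\kappa$ is positive on every curve. This excludes a curve as in proposition~\ref{prop:VP}. Hence $X_j$ is projective, and theorem~\ref{thm:A} is proved.

  For $j\geq2$ the two centers of the $j$th flip have codimensions $N+1-3j\geq3$ and $j$. So it suffices to compute $\ell_\kappa$ on $X_1$. On a line in $\PP^N\setminus S$, the universal complex is an extension of $A\boxtimes\cO$ by $\cO_S[1]\boxtimes\cO(1)$. The degree of $\ell_\kappa$ on this line is therefore
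  \[
    \theta_\kappa(A)+2\theta_\kappa(\cO_S[1])=\kappa.
  \]
  The class $\ell_1$ vanishes on the fibers of $E\to S$, so $\ell_\kappa=\kappa H-a(\kappa-1)E$ for some constant $a$.

  The strict transform of a line joining two distinct points of $S$ has degree $1$ on $H$, and degree $2$ on $E$ by corollary~\ref{cor:stable}(iii). By lemmas~\ref{lemma:span} and~\ref{lemma:degenerate}, its general points are S-equivalent for $\kappa=2$. Hence $a=1$, and
  \begin{equation}
    \label{eq:ell}
    \ell_\kappa=\kappa H-(\kappa-1)E.
  \end{equation}

  It remains to see that the nef classes $\ell_j$ and $\ell_{j+1}$ are not ample on $X_j$. The first vanishes on the fibers of $\PP(\cN^-)\to S^{[j]}$. The second vanishes on the strict transform of a general line in the span of $j+1$ distinct points of $S$, again by lemmas~\ref{lemma:span} and~\ref{lemma:degenerate}.
\end{proof}

\subsection{Application: hypersurfaces through the secant varieties}

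\begin{proof}[Proof of corollary~\ref{cor:C}]
  By \eqref{eq:ell}, the hypersurfaces in question are the members of $|m\ell_\kappa|$ on $X_1$, or equivalently on $X_j$. By theorem~\ref{thm:B} this linear system is free on $X_j$ for sufficiently divisible $m$. So the hypersurfaces have no common point in $\PP^N\setminus\Sec^jS$.

  Conversely, they all contain $S$. For $j\geq2$, the span of $j$ distinct points of $S$ is swept out by rational normal curves of degree $j-1$ through these points. The inequality $\kappa>j$ is equivalent to $jm(\kappa-1)>(j-1)m\kappa$. By B\'ezout's theorem each of our hypersurfaces contains these curves, and therefore contains $\Sec^jS$.
\end{proof}

\subsection{Application: derived categories}

\begin{proof}[Proof of corollary~\ref{cor:D}]
  Consider a standard flip \eqref{eq:flip} of smooth projective varieties, in which $\cN^\pm$ has rank $r^\pm$ and $r^-\geq r^+$. Then $\Db(X^-)$ has a semiorthogonal decomposition into $r^--r^+$ copies of $\Db(B)$ and one copy of $\Db(X^+)$. This is Orlov's blowup formula \cite{Orlov} if $r^+=1$, the equivalence of Bondal--Orlov \cite[theorem~3.6]{BO} if $r^+=r^-$, and \cite[theorem~A]{BFR} in the remaining cases.

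  For the $j$th flip of theorem~\ref{thm:A} we have $B=S^{[j]}$ and $r^--r^+=N+1-4j\geq0$. We conclude by induction, starting from the $N+1$ exceptional line bundles which generate $\Db(\PP^N)$.
\end{proof}

\end{document}
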